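\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\ft}{\mathfrak{t}}

\title{A H\"ormander theorem for stochastic PDEs\\ with space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

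\begin{document}
\maketitle

\begin{abstract}
We prove a version of H\"ormander's theorem for systems of nonlinear stochastic heat equations on the circle with degenerate multiplicative space-time white noise. Under an algebraic condition, which a single noise can satisfy for any number of components, the solution is strong Feller and its finite-dimensional projections have smooth densities. We also give a criterion for unique ergodicity and, for analytic equations without drift, a necessary and sufficient condition for absolute continuity.
\end{abstract}

\tableofcontents

\section{Introduction}

By the theorem of Wong and Zakai, the Stratonovich equation
\begin{equation}\label{e:SDE}
dx=H(x)\,dt+\sum_{i=1}^n G_i(x)\circ dB_i
\end{equation}
is a limit of ordinary differential equations driven by smooth paths. Its qualitative behaviour is therefore a matter of geometry. The support of the solution is described by a control problem \cite{SV}, and the solution has a smooth density as soon as suitable Lie brackets of the vector fields span the state space \cite{Hor}, however degenerate the noise may be.

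Hairer and Pardoux \cite{HP} found the counterpart of the Wong--Zakai theorem for the It\^o equation
\begin{equation}\label{e:SPDE}
du=\partial_x^2u\,dt+H(u)\,dt+\sum_{i=1}^nG_i(u)\,dW_i\;,\qquad x\in S^1=\R/\mathbf Z\;,
\end{equation}
where the $W_i$ are independent cylindrical Wiener processes on $L^2(S^1)$. (For $\R^m$-valued $u$, see their Remark~1.4 and \cite{BGHZ}.) Smooth approximations converge only after subtracting a divergent multiple of $\sum_iDG_i\,G_i$ and some finite terms of degree four in $G$. These are not Lie brackets, and \eqref{e:SPDE} has no Stratonovich form. This raises the question of what replaces the geometry behind \eqref{e:SDE}. When the $G_i$ do not span $\R^m$, what decides whether the noise spreads through the whole system? To our knowledge, the existing results on densities and on the strong Feller property for such systems with multiplicative noise require the $G_i$ to span, see Remark~\ref{rem:lit}.

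We show that the relevant operation is the product $DA\,B$ of two vector fields, and not only its antisymmetric part. As a result, the noise spreads much more easily than in finite dimensions, while brackets with the drift can fail to have any effect.

Throughout, $H,G_i\colon\R^m\to\R^m$ are smooth and all their derivatives of order at least one are bounded. We write $\CC=C(S^1,\R^m)$, and $\CP_T(u_0,\cdot)$ for the law of $u(T)$ when $u(0)=u_0\in\CC$. Let $\CO$ be the algebra of smooth functions $\R^m\to\R$ all of whose derivatives grow at most polynomially. Elements of $\CO^m$ are viewed as vector fields.

\begin{definition}\label{def:V}
Let $\CV\subset\CO^m$ be the smallest $\CO$-module that contains $G_1,\dots,G_n$ and has the following properties.
\begin{enumerate}
\item[(a)] If $A\in\CV$, then $DA\,G_j\in\CV$ for every $j$.
\item[(b)] If $E\subset\R^m$ is a subspace whose elements, viewed as constant fields, belong to $\CV$, and if $DG_i(z)E\subset E$ for all $i$ and $z$, then $DH\,\e\in\CV$ for every $\e\in E$.
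\item[(c)] If $\phi\in\CO$ and $A,B\in\CO^m$ satisfy $\phi A\in\CV$ and $B\in\CV$, then $(D\phi\,B)A\in\CV$.
\end{enumerate}
We say that \emph{condition} (H) holds if $\CV$ contains all constant fields.
\end{definition}

Our main result is the following.

\begin{theorem}\label{theo:main}
Assume that \textup{(H)} holds.
\begin{enumerate}
\item[(i)] There exist $C$ and $N$ such that, for all $T\in(0,1]$ and $u_0,v_0\in\CC$,
\begin{equation}\label{e:TV}
\|\CP_T(u_0,\cdot)-\CP_T(v_0,\cdot)\|_{\rm TV}\le CT^{-N}\bigl(1+\|u_0\|_\infty+\|v_0\|_\infty\bigr)^N\|u_0-v_0\|_\infty\;.
\end{equation}
In particular, $\CP_T$ is strong Feller for every $T>0$.
\item[(ii)] For every $T>0$, every $u_0\in\CC$ and every continuous linear surjection $\pi\colon\CC\to\R^k$, the law of $\pi u(T)$ has a smooth density. This applies to $(u(T,x_1),\dots,u(T,x_l))$ for any distinct points $x_j$.
\end{enumerate}
\end{theorem}

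Rule (a) alone already gives a large class of examples. Call \emph{words} the fields obtained from the $G_i$ by applying the maps $A\mapsto DA\,G_j$ finitely many times. Suppose that finitely many words $B_l$ satisfy, for some $c,N>0$,
\begin{equation}\label{e:words}
\Gamma(z):=\sum_lB_l(z)B_l(z)^{\top}\ge c\,(1+|z|)^{-N}\,\mathrm{Id}\;.
\end{equation}
Then (H) holds for every drift, since $\e=\sum_l\langle B_l,\Gamma^{-1}\e\rangle B_l$. Viewing the $G_i$ as differential operators, the words are the fields $G_{j_1}\cdots G_{j_k}\,\mathrm{id}$, so every iterated Lie bracket of the $G_i$ is a linear combination of words. H\"ormander's bracket condition on $G_1,\dots,G_n$, in the quantitative form \eqref{e:words}, therefore implies (H). Words also govern irreducibility.

\begin{theorem}\label{theo:support}
If the words span $\R^m$ at every point, then $\CP_T(u_0,\cdot)$ has full support in $\CC$ for all $T>0$ and $u_0\in\CC$. If \textup{(H)} holds as well, then for each $T>0$ the measures $\CP_T(u_0,\cdot)$, $u_0\in\CC$, are mutually equivalent. There is then at most one invariant probability measure and, if there is one, $\CP_T(u_0,\cdot)$ converges to it in total variation for every $u_0$.
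\end{theorem}

For absolute continuity we can identify the exact obstruction. Let $E(z)$ be the smallest subspace of $\R^m$ that contains the vectors $G_i(z)$ and satisfies $D^kG_i(z)(E(z),\dots,E(z))\subset E(z)$ for all $i$ and all $k\ge1$. Set $U=\{z:E(z)=\R^m\}$.

\begin{theorem}\label{theo:sharp}
For every $T>0$, every $u_0\in\CC$ and all distinct $x_1,\dots,x_k\in S^1$, the restriction to $U^k$ of the law of $(u(T,x_1),\dots,u(T,x_k))$ is absolutely continuous.

If the $G_i$ are real analytic and $H=0$, then all these laws are absolutely continuous if and only if there is no proper affine subspace of $\R^m$ (possibly a point) to which all the $G_i$ are tangent.
\end{theorem}

We first illustrate these statements and compare them with what was known.

\begin{remark}
One noise is enough. Take $n=1$, $m=2k+1$ and
\[
G(z)=(1,\cos z_1,\sin z_1,\dots,\cos kz_1,\sin kz_1)\;.
\]
The words are the fields $\partial_{z_1}^lG$. The Wronskian of the components of $G$ is a non-zero constant, so \eqref{e:words} holds and all three theorems apply, for any $H$. By contrast, when $H=0$ the solution to \eqref{e:SDE} never leaves an integral curve of $G$.
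\end{remark}

\begin{remark}
Rules (b) and (c) allow the noise to travel through the drift. Take $n=1$, $G=g\,\e_1$ with $g\ge1$, and $H(z)=(H_1(z),\cos z_1,\dots,\cos z_{m-1})$. If $\e_1,\dots,\e_k\in\CV$, then (b) gives $\sin z_k\,\e_{k+1}\in\CV$ and (c) gives $\cos z_k\,\e_{k+1}\in\CV$. Hence $\e_{k+1}\in\CV$, and (H) holds by induction. For constant $G$ and linear $H$, (H) follows from Kalman's rank condition.
\end{remark}

\begin{remark}\label{rem:counter}
The classical parabolic H\"ormander condition, which allows arbitrary brackets with the drift, is \emph{not} sufficient. Take $m=n=2$, $H(z)=4\pi^2z$ and $G_i=g\,\e_i$ with $g(z)=(|z|^2-1)/(|z|^2+1)$. The $G_i$ span $\R^2$ off the unit circle and the brackets $[H,G_i]$ span $\R^2$ on it. Nevertheless, \eqref{e:SPDE} has the deterministic solution $u(t,x)=(\cos2\pi x,\sin2\pi x)$.
\end{remark}

\begin{remark}\label{rem:lit}
For $m=1$, densities were studied in \cite{PZh,BP,MN,CHN}. For systems, smooth densities were obtained in \cite{DKN} for uniformly invertible $G$. The strong Feller results of \cite{PZa,HM18} also require invertibility, and \cite{EH} allows finitely many unforced Fourier modes. The infinite-dimensional H\"ormander theorems of \cite{Oco,BT,BM,HM11,GH} concern equations driven by finitely many Brownian motions. They give densities for finite-dimensional projections or the asymptotic strong Feller property, but not the strong Feller property itself. In our setting, infinitely many modes may be unforced.
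\end{remark}

\begin{remark}
The mechanism behind rule (a) is the one that produces the divergent counterterm of \cite{HP}. Over a time $\delta$, the solution fluctuates by $\delta^{1/4}$. A control of size $\delta^{-1/4}$ in the direction $A(u)$, correlated with this fluctuation, therefore has mean $DA\,G_j$. Since it decorrelates in time $\delta$, its random part has an effect of order $\delta^{-1/4}\delta^{1/2}$, which vanishes as $\delta\to0$. For \eqref{e:SDE} the same computation gives $\delta^{-1/2}\delta^{1/2}=1$. The controls are \emph{adapted}, so we need neither a pathwise solution theory nor a version of Norris's lemma.

Several ingredients have precedents. Shifts of the noise that change renormalisation constants are used in the support theorem of \cite{HS}. Generating directions by fast oscillations is the method of \cite{AS}. Exact null control is obtained from approximate control on shrinking time intervals in \cite{LR}, and the passage from control to gradient bounds is that of \cite{EL,HM11}.
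\end{remark}

\begin{remark}
Some questions remain open. We do not know whether the strong Feller property or smoothness of densities holds under the hypothesis of Theorem~\ref{theo:sharp}, and we have no necessary and sufficient condition that takes the drift into account. For affine $G_i$ there is no gap between the three theorems. In that case a fixed finite set of words spans $E(z)$ for every $z$, and $U=\R^m$ implies \eqref{e:words} because a positive polynomial is bounded below by a negative power of $1+|z|$.
\end{remark}

\section{Preliminaries}

\subsection{Notation}

We fix a finite horizon $\bar T$, and all times belong to $[0,\bar T]$. The filtration $(\CF_t)$ is generated by $W$ and by a $\sigma$-field $\CF_0$ independent of $W$. The initial condition is $\CF_0$-measurable, which allows us to restart the equation. We write $|X|_p$ for the norm in $L^p(\Omega)$, always with $p\ge2$, and
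\[
\|f\|_p=\sup_{t,x}|f(t,x)|_p\;,
\]
the supremum being over the time interval under consideration. The notation $X=O(\lambda)$ means that $|X|_p\lesssim\lambda$ for every $p$. Implicit constants may depend on $p$, on $\bar T$ and on the vector fields involved. The exponent $a$ may change from line to line, but it \emph{never depends on $p$}.

Let $P_t(x)$ be the heat kernel on $S^1$ and $P_tf=P_t*f$. One has $P_t(x)\asymp t^{-1/2}\exp(-|x|^2/4t)$, so that
\begin{equation}\label{e:heat}
P_t(x)^2\asymp t^{-1/2}P_{t/2}(x)\;,\qquad\int P_t(x)|x|^\alpha\,dx\lesssim t^{\alpha/2}\quad(\alpha\ge0)\;.
\end{equation}
For predictable $f$ and $g$, set
\[
Kf(t,x)=\int_0^tP_{t-s}f(s)(x)\,ds\;,\qquad K_ig(t,x)=\int_0^t\!\!\int P_{t-s}(x-y)g(s,y)\,W_i(ds,dy)\;.
\]
Solutions are mild, so \eqref{e:SPDE} reads $u=Pu_0+KH(u)+\sum_iK_iG_i(u)$. We use the following standard estimates, see \cite{Wal}. By the Burkholder--Davis--Gundy and Young inequalities,
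\begin{align}
|K_ig(t,x)|_p^2&\lesssim\int_0^t\!\!\int P_{t-s}(x-y)^2\,|g(s,y)|_p^2\,dy\,ds\;,\label{e:BDG}\\
\|K_ig(t)\|_{L^p(\Omega\times S^1)}^2&\lesssim\int_0^t(t-s)^{-1/2}\|g(s)\|_{L^p(\Omega\times S^1)}^2\,ds\;.\label{e:BDG2}
\end{align}
If $\zeta=(t,x)$ and $\zeta'=(t',x')$ are at parabolic distance $d=|t-t'|^{1/2}+|x-x'|$, then
\begin{equation}\label{e:incr}
\begin{gathered}
|Kf(\zeta)-Kf(\zeta')|_p\lesssim d\,\|f\|_p\;,\qquad|K_ig(\zeta)-K_ig(\zeta')|_p\lesssim d^{1/2}\|g\|_p\;,\\
|P_tu_0(x)-P_{t'}u_0(x')|\lesssim(t\wedge t')^{-1/4}d^{1/2}\|u_0\|_\infty\;.
\end{gathered}
\end{equation}
Consequently, if $\|u_0\|_\infty\le R$ almost surely, with $R\ge1$, then
\begin{equation}\label{e:ureg}
\sup_{t,x}|u(t,x)|=O(R)\;,\qquad u(\zeta)-u(\zeta')=O\bigl(R\,(t\wedge t')^{-1/4}d^{1/2}\bigr)\;.
\end{equation}
For $\phi\in\CO$, the same bounds hold for $\phi(u)$ with $R$ replaced by $R^a$.

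\subsection{The linearised equation}

Given a predictable $\R^m$-valued forcing $f$, consider
\begin{equation}\label{e:lin}
w=Pw_0+K\bigl(DH(u)w+f\bigr)+\sum_iK_i\bigl(DG_i(u)w\bigr)\;.
\end{equation}
We write its solution as $w=Jw_0+\CR f$. Since $DH$ and $DG_i$ are bounded, \eqref{e:BDG} and Gronwall's lemma show that, on $[0,T]$,
\begin{equation}\label{e:resp}
\|\CR f\|_p\lesssim\|Kf\|_p\;,\qquad\|\CR f-Kf\|_p\lesssim\tau^{1/4}\|Kf\|_p\quad\text{if $f=0$ on $[0,T-\tau]$.}
\end{equation}
Similarly, by \eqref{e:BDG2}, $\CR$ maps predictable elements of $L^2(\Omega\times[0,T]\times S^1)$ continuously into $C([0,T],L^2(\Omega\times S^1))$. The process $Jw_0$ is the derivative of $u$ with respect to its initial condition in the direction $w_0$.

Let $\CD$ be the Malliavin derivative with respect to $W$. For deterministic $u_0$, the variables $u(t,x)$ belong to $\mathbf D^\infty$, with Sobolev norms bounded uniformly in $(t,x)$, and their derivatives solve the equations obtained by differentiating the mild equation. This is proved in \cite{BP} and \cite[Sec.~4]{DKN} on an interval, by a Picard iteration that is identical on $S^1$. For random $u_0$ we apply it conditionally on $\CF_0$.

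Write $G(u)h=\sum_iG_i(u)h_i$, and call a predictable $\R^n$-valued $h$ \emph{admissible} if $\E\iint(1+|u|^2)|h|^2<\infty$. Integrating the equation for $\CD u$ against $h$ gives
\begin{equation}\label{e:Dh}
\langle\CD u(t),h\rangle=\CR\bigl(G(u)h\bigr)(t)\;.
\end{equation}
If $h$ vanishes on $[0,s]$, then the duality between $\CD$ and the It\^o integral, applied to $Zh$ for bounded $\CF_s$-measurable $Z$, yields
\begin{equation}\label{e:IBP}
\E\bigl[D\Phi(u(t))\,\CR(G(u)h)(t)\,\big|\,\CF_s\bigr]=\E\Bigl[\Phi(u(t))\int_s^t\langle h,dW\rangle\,\Big|\,\CF_s\Bigr]\;.
\end{equation}
We use this in two cases. In the first, $h$ is admissible and $\Phi$ is a $C_b^\infty$ function of finitely many Fourier coefficients. In the second, $\|h\|_p<\infty$ for all $p$ and $\Phi(u(t))=\phi(u(t,x))$ with $\phi\in\CO$.

\section{Attainable vector fields}\label{sec:attain}

The aim of this section is to show that a forcing in any direction of $\CV$ can be imitated by a predictable shift of the noise, at a cost that is polynomial in the accuracy.

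\begin{definition}\label{def:approx}
A field $A\in\CO^m$ is \emph{approximable} by $A_1,\dots,A_l\in\CO^m$ if there exist $N$ and, for every $p$, constants $q$ and $C$ with the following property. Let $T\le\bar T$ and $\eps\in(0,1]$, let $\|u_0\|_\infty\le1/\eps$ almost surely, and let $\theta$ be a real predictable field on $[0,T]\times S^1$ with $\|\theta\|_p<\infty$ for all $p$. Then there are predictable $\theta_1,\dots,\theta_l$ such that, for every $p$,
\[
\|\theta_k\|_p\le C\eps^{-N}\|\theta\|_q\;,\qquad\sup_x\Bigl|\CR\Bigl(\sum_k\theta_kA_k(u)-\theta A(u)\Bigr)(T,x)\Bigr|_p\le C\eps\|\theta\|_q\;,
\]
and such that the $\theta_k$ vanish on $[0,s]$ whenever $\theta$ does. We call $A$ \emph{attainable} if it is approximable by $G_1,\dots,G_n$.
\end{definition}

If $A$ is approximable by attainable fields, then it is attainable: apply the definition to each $\theta_k$ with accuracy $\eps^{N+1}$. Sums of attainable fields are attainable, and $\phi A$ is approximable by $A$ for $\phi\in\CO$, by taking $\theta_1=\theta\phi(u)$. The attainable fields therefore form an $\CO$-module containing the $G_i$. We now check the three rules of Definition~\ref{def:V}. We write $R=1/\eps$ and use the following averaging estimate.

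\begin{lemma}\label{lem:avg}
Let $M$ be predictable and vanish on $[0,\delta]$, and assume that $\E[M(t,x)\,|\,\CF_{t-\delta}]=0$ for $t>\delta$. Then $\|KM\|_p\lesssim\delta^{1/2}\|M\|_p$.
\end{lemma}

\begin{proof}
Write $KM(t,x)=\sum_kD_k$, where $D_k$ is the contribution of the times in $(k\delta,(k+1)\delta]$. Then $D_k$ is $\CF_{(k+1)\delta}$-measurable, it is centred given $\CF_{(k-1)\delta}$, and $|D_k|_p\le\delta\|M\|_p$. The even and the odd terms form two martingale difference sequences, each with at most $\bar T/\delta$ non-zero terms. The claim follows from Burkholder's inequality.
\end{proof}

\subsection{Differentiation along the noise}

Fix $j\le n$ and $r\in(0,1]$. For $t>r^2$, set
\[
X_i(t,x)=\int_{t-r^2}^t\!\int P_{t-s}(x-y)\,W_i(ds,dy)\;,\qquad Y=\frac{X_j}{\E X_j^2}\;,\qquad\hat Y=Y\one_{|Y|\le1/r}\;.
\]
These variables are independent of $\CF_{t-r^2}$, and $\E X_i^2\asymp r$. Hence $Y=O(r^{-1/2})$ and $\E X_iY=\delta_{ij}$. Since $|Y-\hat Y|\le r^2|Y|^3$, we also have $Y-\hat Y=O(r^{1/2})$. Given $\theta$, define
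\begin{equation}\label{e:thetar}
\theta^{(r)}(t,x)=\one_{t>r^2}\,\theta(t-r^2,x)\,\hat Y(t,x)\;.
\end{equation}
The second alternative in the next lemma will be needed in Section~\ref{sec:support}.

\begin{lemma}\label{lem:key}
Let $A\in\CO^m$, and let $v=Pu_0+Kb+\sum_iK_iG_i(v)$ with $\|u_0\|_\infty\le R$ and $b$ predictable. Assume either that $v=u$ and $b=H(u)$, or that $A$ and the $G_i$ have compact support and $b=O(r^{-1/2})$. Then
\[
\bigl\|K\bigl(\theta^{(r)}A(v)-\theta\,(DA\,G_j)(v)\bigr)\bigr\|_p\lesssim R^ar^{1/2}\|\theta\|_{2p}\;.
\]
\end{lemma}

\begin{proof}
In both cases $b=O(Rr^{-1/2})$ and $G_i(v)=O(R)$. Fix $t>r^2$ and $x$, and set $s=t-r^2$ and $\bar v=P_{r^2}v(s)(x)$. If $s'\ge s$ and $(s',y)$ is at parabolic distance $d$ from $(s,x)$, then \eqref{e:incr} gives
\[
v(s',y)-v(s,x)=O\bigl(Rs^{-1/4}d^{1/2}+Rr^{-1/2}d\bigr)\;.
\]
Write the mild equation on $[s,t]$ and freeze the coefficient $G_i(v)$ at $(s,x)$. By \eqref{e:heat} and \eqref{e:BDG},
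\[
v(t,x)-\bar v=\sum_iG_i(v(s,x))X_i(t,x)+O(Rs^{-1/4}r)\;.
\]
The same estimates give $v(t,x)-\bar v=O(Rr^{1/2})$ and $\bar v-v(s,x)=O(Rs^{-1/4}r^{1/2})$. Taylor's formula at $\bar v$ then yields, with $B_i=DA\,G_i$,
\[
A(v(t,x))=A(\bar v)+\sum_iB_i(v(s,x))X_i(t,x)+O(R^as^{-1/4}r)\;.
\]
Multiplying by $Y$ and then replacing $Y$ by $\hat Y$ on the left, we obtain
\begin{equation}\label{e:expand}
\hat Y\,A(v(t,x))=B_j(v(s,x))+M(t,x)+O(R^as^{-1/4}r^{1/2})\;,
\end{equation}
where
\[
M=YA(\bar v)+\sum_iB_i(v(s,x))\,(X_iY-\delta_{ij})\;.
\]
This term is centred given $\CF_s$, and $M=O(R^ar^{-1/2})$.

Now multiply \eqref{e:expand} by $\theta(s,x)$, which is $\CF_s$-measurable, and apply $K$. By Lemma~\ref{lem:avg} with $\delta=r^2$, the contribution of $M$ has norm $\lesssim r\cdot R^ar^{-1/2}\|\theta\|_{2p}$. The remainder obeys the same bound because $s^{-1/4}$ is integrable. The first term gives $K(\theta B_j(v))((t-r^2)\vee0,x)$. By \eqref{e:incr}, this differs from $K(\theta B_j(v))(t,x)$ by $\lesssim R^ar\|\theta\|_{2p}$ in $L^p$.
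\end{proof}

Take $r=\eps^{2a+2}$ and note that $\|\theta^{(r)}\|_p\le r^{-1}\|\theta\|_p$. By \eqref{e:resp}, the field $DA\,G_j$ is approximable by $A$. This proves that attainable fields satisfy rule (a).

\subsection{Transmission through the drift}

\begin{lemma}\label{lem:drift}
Let $E$ be a subspace with $DG_i(z)E\subset E$ for all $i$ and $z$, and let $\e\in E$. Then $DH\,\e$ is approximable by a basis of $E$.
\end{lemma}

\begin{proof}
Let $\Lambda\ge1$ and $\bar\theta=\theta\one_{t\le T-\Lambda^{-1/2}}$. Define $K^\Lambda$ and $K_i^\Lambda$ like $K$ and $K_i$, but with the kernel $\exp(-\Lambda t)P_t$. Let $y$ solve
\[
dy=\partial_x^2y\,dt+\Lambda(\bar\theta\e-y)\,dt+\sum_iDG_i(u)y\,dW_i\;,\qquad y(0)=0\;.
\]
Equivalently, $y=\psi\e+\sum_iK_i^\Lambda(DG_i(u)y)$ with $\psi=\Lambda K^\Lambda\bar\theta$. Picard iteration shows that $y$ takes values in $E$ and that it vanishes on $[0,s]$ if $\theta$ does. We have $\|\psi\|_p\le\|\theta\|_p$ and $|\psi(T,x)|_p\le\exp(-\Lambda^{1/2})\|\theta\|_p$. By \eqref{e:BDG} and Gronwall's lemma, $\|y\|_p\lesssim\|\theta\|_p$. Since $\|K_i^\Lambda g\|_p\lesssim\Lambda^{-1/4}\|g\|_p$, it follows that
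\begin{equation}\label{e:ypsi}
\|y-\psi\e\|_p+\sup_x|y(T,x)|_p\lesssim\Lambda^{-1/4}\|\theta\|_p\;.
\end{equation}

Set $f=\Lambda(\bar\theta\e-y)$. This forcing is $E$-valued, and $\|f\|_p\lesssim\Lambda\|\theta\|_p$. Comparing the equation for $y$ with \eqref{e:lin} gives $y=\CR(f-DH(u)y)$. Writing $B=DH(u)\e$, we obtain
\[
\CR(f-\theta B)=y+\CR\bigl(DH(u)(y-\psi\e)\bigr)+\CR\bigl((\bar\theta-\theta)B\bigr)+\CR\bigl((\psi-\bar\theta)B\bigr)\;.
\]
By \eqref{e:resp} and \eqref{e:ypsi}, the first three terms at time $T$ have norm $\lesssim\Lambda^{-1/4}\|\theta\|_p$. For the last one, \eqref{e:ureg} gives
\[
\bigl|\bigl(\psi B-\Lambda K^\Lambda(\bar\theta B)\bigr)(t,x)\bigr|_p\lesssim R\,\|\theta\|_{2p}\int_0^t\Lambda\exp\bigl(-\Lambda(t-s)\bigr)\,s^{-1/4}(t-s)^{1/4}\,ds\;.
\]
The integral of the right hand side over $t\le T$ is $\lesssim R\Lambda^{-1/4}\|\theta\|_{2p}$. Moreover $K(\Lambda K^\Lambda g-g)=-K^\Lambda g$ for every $g$, and this has norm at most $\Lambda^{-1}\|g\|_p$. Hence $\|K((\psi-\bar\theta)B)\|_p\lesssim R\Lambda^{-1/4}\|\theta\|_{2p}$. We conclude by \eqref{e:resp}, choosing $\Lambda=\eps^{-8}$ and taking for the $\theta_k$ the coordinates of $f$.
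\end{proof}

\subsection{Division}

The idea behind rule (c) is that $\phi(u)$ is rarely small at points where $\phi$ has a non-zero derivative in an attainable direction.

\begin{lemma}\label{lem:div}
Let $\phi\in\CO$, let $A\in\CO^m$ and let $B$ be attainable. Then $(D\phi\,B)A$ is approximable by $\phi A$.
\end{lemma}

\begin{proof}
Let $N$ be the exponent of $B$ in Definition~\ref{def:approx}. Let $r\le\eps$, and set $\delta=r^{3N+3}$ and $\psi=D\phi\,B$. Fix a smooth $\chi$ with $\one_{[-1,1]}\le\chi\le\one_{[-2,2]}$, and write $\chi_\delta=\chi(\phi(u)/\delta)$. We take
\[
\theta_1=\theta\,\psi(u)\,\frac{1-\chi_\delta}{\phi(u)}\;,\qquad\|\theta_1\|_p\lesssim R^a\delta^{-1}\|\theta\|_{2p}\;.
\]
The error in the forcing is $\theta\chi_\delta\psi(u)A(u)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:CS}
\bigl\|K\bigl(\theta\chi_\delta\psi(u)A(u)\bigr)\bigr\|_p\lesssim R^a\|\theta\|_{4p}\,\|KQ\|_p^{1/2}\;,\qquad Q=\chi_\delta\,\psi(u)^2\;.
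\end{equation}

To bound $KQ$, fix $t>r^2$ and $x$, and set $s=t-r^2$. Apply the attainability of $B$ with terminal time $t$, accuracy $r^3$ and coefficient $\theta_0=r^{-2}\one_{(s,t]}$. This gives a control $h=O(r^{-3N-2})$ that vanishes on $[0,s]$. By \eqref{e:resp} and \eqref{e:ureg}, the variable $w=\CR(G(u)h)(t,x)$ satisfies
\[
w=\CR(\theta_0B(u))(t,x)+O(r)=B(u(t,x))+O(R^as^{-1/4}r^{1/2})\;.
\]
Let $\Psi(\lambda)=\int_0^\lambda\chi(\lambda'/\delta)\,d\lambda'$, so that $|\Psi|\le2\delta$, and let $\Phi=\Psi(\phi)\psi\in\CO$. Then
\[
D\Phi(u(t,x))\,w=\chi_\delta\,\psi\,D\phi\,w+\Psi(\phi)\,D\psi\,w=Q(t,x)+O(R^as^{-1/4}r^{1/2})\;.
\]
On the other hand, $\Phi(u(t,x))\int_s^t\langle h,dW\rangle=O(R^a\delta r^{-3N-2})=O(R^ar)$. It follows from \eqref{e:IBP} that
\[
\E[Q(t,x)\,|\,\CF_{t-r^2}]=O\bigl(R^a(t-r^2)^{-1/4}r^{1/2}\bigr)\;.
\]
Since $Q=O(R^a)$, the centred part of $Q$ contributes $O(R^ar)$ to $KQ$ by Lemma~\ref{lem:avg}, and the times $t\le r^2$ contribute $O(R^ar^2)$. Thus $\|KQ\|_p\lesssim R^ar^{1/2}$. The right hand side of \eqref{e:CS} is therefore $\lesssim R^ar^{1/4}\|\theta\|_{4p}$, and we take $r=\eps^{4a+4}$.
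\end{proof}

We have shown that every element of $\CV$ is attainable. Applying this to the constant fields gives the conclusion of this section.

\begin{proposition}\label{prop:control}
Assume \textup{(H)}. There exist $N$ and, for every $p$, an exponent $q$ such that the following holds. If $T\le\bar T$, $\eps\in(0,1]$ and $\|u_0\|_\infty\le1/\eps$ almost surely, then for every bounded predictable $\R^m$-valued $f$ there is a predictable $h$ such that, for every $p$,
\[
\|h\|_p\lesssim\eps^{-N}\|f\|_q\;,\qquad\sup_x\bigl|\CR\bigl(G(u)h-f\bigr)(T,x)\bigr|_p\lesssim\eps\,\|f\|_q\;.
\]
\end{proposition}

\section{Proof of the main result}

\subsection{The strong Feller property}

Here $\bar T=1$. We first show that a short burst of control reduces a perturbation by a power of its duration.

\begin{lemma}\label{lem:step}
Assume \textup{(H)}. There exists $N$ with the following property. Let $\tau\le1$, and let $u_0$ and $w_0$ be $\CF_0$-measurable, with $\|u_0\|_\infty$ having all moments and $w_0\in L^4(\Omega\times S^1)$. Then there is an admissible $h$ on $[0,\tau]$ such that $w=Jw_0+\CR(G(u)h)$ satisfies
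\begin{gather*}
\|w(\tau)\|_{L^4(\Omega\times S^1)}\lesssim\tau^{1/4}\|w_0\|_{L^4(\Omega\times S^1)}\;,\\
\E\int_0^\tau\!\!\int(1+|u|^2)|h|^2\lesssim\tau^{-N}\,\E\bigl[(1+\|u_0\|_\infty)^N\|w_0\|_{L^4(S^1)}^2\bigr]\;.
\end{gather*}
\end{lemma}

\begin{proof}
On $\{w_0=0\}$ take $h=0$. Split the rest of $\Omega$ into the countably many events
\[
\{R-1\le\|u_0\|_\infty<R\;,\ \lambda/2<\|w_0\|_{L^4(S^1)}\le\lambda\}\;,\qquad R\in\{1,2,\dots\}\;,\quad\lambda\in2^{\mathbf Z}\;.
\]
They belong to $\CF_0$, so conditioning on one of them preserves our setting. It suffices to prove both bounds under each of these conditional measures, with uniform constants, and then to sum.

Take $f(t)=-2\tau^{-1}\one_{(\tau/2,\tau]}(t)\,P_tw_0$, so that $|f|\lesssim\lambda\tau^{-2}$. Then $P_tw_0+Kf(t)=\mu(t)P_tw_0$, where $0\le\mu\le1$ and $\mu(\tau)=0$. By \eqref{e:lin}, \eqref{e:BDG2} and Gronwall's lemma, $\tilde w=Jw_0+\CR f$ is bounded by a multiple of $\lambda$ in $L^4(\Omega\times S^1)$. Inserting this into \eqref{e:lin} at time $\tau$ gives
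\[
\|\tilde w(\tau)\|_{L^4(\Omega\times S^1)}\lesssim\tau^{1/4}\lambda\;.
\]
Now apply Proposition~\ref{prop:control} to $f$ with $\eps=\tau^3/R$. The resulting $h$ satisfies $(w-\tilde w)(\tau,x)=O(\tau\lambda)$ and $h=O((R/\tau^3)^N\tau^{-2}\lambda)$. Since $u=O(R)$, both bounds follow after increasing $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}(i)]
Fix deterministic $u_0,w_0\in\CC$ and $T\le1$. Set $t_k=(1-2^{-k})T$ and $\tau_k=t_{k+1}-t_k=2^{-k-1}T$. We construct $h$ and $w=Jw_0+\CR(G(u)h)$ successively on the intervals $[t_k,t_{k+1}]$, applying Lemma~\ref{lem:step} with initial $\sigma$-field $\CF_{t_k}$ and initial data $(u(t_k),w(t_k))$. This gives
\[
\|w(t_k)\|_{L^4(\Omega\times S^1)}\le C^k\prod_{l<k}\tau_l^{1/4}\,\|w_0\|_\infty\le C^k2^{-k^2/8}\|w_0\|_\infty\;.
\]
This decay beats the growth of the cost. Indeed, by the Cauchy--Schwarz inequality and \eqref{e:ureg},
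\begin{align*}
\E\int_0^T\!\!\int(1+|u|^2)|h|^2&\lesssim(1+\|u_0\|_\infty)^N\|w_0\|_\infty^2\sum_{k\ge0}\tau_k^{-N}C^{2k}2^{-k^2/4}\\
&\lesssim T^{-N}(1+\|u_0\|_\infty)^N\|w_0\|_\infty^2\;.
\end{align*}
In particular $h$ is admissible on $[0,T]$. Hence $w$ is continuous on $[0,T]$ with values in $L^2(\Omega\times S^1)$, and $w(T)=0$. In other words, $Jw_0(T)=-\CR(G(u)h)(T)$.

Let $\Phi$ be a $C_b^\infty$ function of finitely many Fourier coefficients. By \eqref{e:IBP}, the derivative of $\CP_T\Phi$ at $u_0$ in the direction $w_0$ equals
\[
\E\bigl[D\Phi(u(T))\,Jw_0(T)\bigr]=-\E\Bigl[\Phi(u(T))\int_0^T\langle h,dW\rangle\Bigr]\;.
\]
By It\^o's isometry, it is bounded by a multiple of $T^{-N/2}(1+\|u_0\|_\infty)^{N/2}\|w_0\|_\infty\sup|\Phi|$. Integrate along the segment from $u_0$ to $v_0$. Such functions $\Phi$ determine the total variation norm on $\CC$, so \eqref{e:TV} follows. For $T>1$, the strong Feller property follows from the semigroup property.
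\end{proof}

\subsection{Smoothness of densities}

\begin{proof}[Proof of Theorem~\ref{theo:main}(ii)]
Take $\bar T=T$. The map $\pi$ is given by integration against a finite matrix-valued measure, so $F=\pi u(T)$ belongs to $\mathbf D^\infty$. By Malliavin's criterion \cite[Sec.~2.1]{Nua}, it suffices to show that the smallest eigenvalue $\lambda_{\min}$ of its Malliavin matrix has all negative moments.

Choose smooth $g_1,\dots,g_k$ such that $\pi g_l=\e_l$, the $l$th basis vector of $\R^k$. For small $\eps$, set $f_l=\eps^{-1}\one_{(T-\eps,T]}\,g_l$. By \eqref{e:resp}, $\CR f_l(T,x)=g_l(x)+O(\eps^{1/4})$ uniformly in $x$. Apply Proposition~\ref{prop:control} to $f_l$ with accuracy $\eps^2$. In view of \eqref{e:Dh}, we obtain controls $h_l$ with
\[
h_l=O(\eps^{-2N-1})\;,\qquad\langle\CD F,h_l\rangle=\e_l+\rho_l\;,\qquad\rho_l=O(\eps^{1/4})\;.
\]
For every $p$, outside an event of probability $\lesssim\eps^{p/4}$, we have $\sum_l|\rho_l|^2\le1/4$ and $\sum_l\|h_l\|_{L^2}^2\le\eps^{-4N-4}$. When these bounds hold, every unit vector $\ell\in\R^k$ satisfies
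\[
\frac12\le\Bigl\langle\CD(\ell\cdot F),\sum_l\ell_lh_l\Bigr\rangle\le\eps^{-2N-2}\,\|\CD(\ell\cdot F)\|_{L^2}\;.
\]
Hence $\P(\lambda_{\min}<\eps^{4N+4}/4)\lesssim\eps^{p/4}$. Since $N$ does not depend on $p$, the claim follows.
\end{proof}

\section{Irreducibility}\label{sec:support}

\begin{proof}[Proof of Theorem~\ref{theo:support}]
Fix $T>0$, $u_0,g\in\CC$ and $\delta>0$. Choose $R\ge1$ such that $\|u_0\|_\infty\le R$, $\|g\|_\infty\le R$ and $\P(\sup|u|\le R)\ge1/2$, where suprema are over $[0,T]\times S^1$. We show that $u$ belongs with positive probability to the open set
\[
\mathcal U=\{v\in C([0,T]\times S^1,\R^m):\sup|v|<R+2\;,\ \|v(T)-g\|_\infty<\delta\}\;.
\]
Modifying the coefficients outside the ball of radius $R+3$ changes neither of these probabilities, nor the words inside that ball. We may therefore assume that $H$ and the $G_i$, and hence all words, have compact support, and that the words span $\R^m$ on $\{|z|<R+3\}$. Let $\Sigma$ be the support of the law of $u$ in $C([0,T]\times S^1,\R^m)$.

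\medskip\noindent\emph{Step 1.} We claim that if $v$ solves \eqref{e:SPDE} with an additional drift $\sum_l\theta_lB_l(v)$, where the $B_l$ are finitely many words and the $\theta_l$ are bounded and predictable, then $v\in\Sigma$ almost surely. We argue by induction on the total number of differentiations in the $B_l$. If there are none, then the laws of $v$ and $u$ are equivalent by Girsanov's theorem.

Otherwise, say $B_1=DA\,G_j$ for a word $A$. Let $v_r$ solve the same equation with $\theta_1B_1$ replaced by $\theta_1^{(r)}A$, see \eqref{e:thetar}. Since $\theta_1^{(r)}$ is bounded for each $r$, the induction hypothesis gives $v_r\in\Sigma$. The total drift of $v_r$ is $O(r^{-1/2})$, so Lemma~\ref{lem:key} applies to it. It shows that $v_r$ satisfies the mild equation of $v$ up to an error $O(r^{1/2})$. By Gronwall's lemma, $v_r-v=O(r^{1/2})$.

Together with \eqref{e:incr}, this shows that the increments of $v_r-v$ over a parabolic distance $d$ are
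\[
O\bigl(r^{1/2}\wedge(d^{1/2}+r^{-1/2}d)\bigr)=O(r^{1/4}d^{1/4})\;.
\]
By Kolmogorov's criterion, $v_r\to v$ uniformly, in probability. Since $\Sigma$ is closed, the claim follows.

\medskip\noindent\emph{Step 2.} For small $\tau$, let $s=T-\tau$, let $\Omega'=\{\sup_{t\le s,\,x}|u|\le R\}$, and set
\[
f(t)=\tau^{-1}\one_{\Omega'}\one_{t>s}\,P_{t-s}\bigl(g-u(s)\bigr)\;.
\]
This field is bounded and predictable. Let $\tilde v$ solve \eqref{e:SPDE} with the additional drift $f$. It equals $u$ up to time $s$. On $\Omega'$ and for $t\ge s$,
\[
\tilde v(t)=(1-\mu)P_{t-s}u(s)+\mu P_{t-s}g+\eta(t)\;,\qquad\mu=(t-s)/\tau\;,
\]
where $\eta$ collects the contributions of $H$ and of the noise after time $s$. The coefficients are bounded, so $\sup|\eta|\to0$ in probability as $\tau\to0$. Since $\P(\Omega')\ge1/2$ and $P_\tau g\to g$, we have $\P(\tilde v\in\mathcal U)>0$ for small $\tau$.

Let $\chi$ be smooth, equal to $1$ on $\{|z|\le R+2\}$ and compactly supported in $\{|z|<R+3\}$. The solution $v$ with additional drift $\chi(v)f$ coincides with $\tilde v$ on the event $\{\tilde v\in\mathcal U\}$. By a partition of unity, each field $\chi\e_k$ is a finite combination of words with smooth bounded coefficients. Step~1 therefore applies to $v$. It follows that $\mathcal U$ meets $\Sigma$, so $\P(u\in\mathcal U)>0$.

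\medskip
This proves that the support is full. Under (H) the semigroup is also strong Feller. Mutual equivalence and uniqueness of the invariant measure then follow from the theorems of Khas'minskii and Doob \cite[Prop.~4.1.1, Thm~4.2.1]{DPZ}. For convergence in total variation from every initial condition, see \cite{KS}.
\end{proof}

\section{The sharp condition for absolute continuity}

The proof of Theorem~\ref{theo:sharp} is independent of Section~\ref{sec:attain}. We show that higher Malliavin derivatives of $u$, taken in directions concentrated at a small scale, reproduce all of $E(z)$. We also show that, to leading order, they must lie in the range of the first derivative.

Given deterministic directions $g_1,\dots,g_l\in L^2([0,T]\times S^1,\R^n)$ and $I\subset\{1,\dots,l\}$, write $\CD_I=\prod_{\alpha\in I}\CD_{g_\alpha}$.

\subsection{A constant rank lemma}

\begin{lemma}\label{lem:rank}
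Let $F\in\mathbf D^\infty(\R^k)$ and $l\ge1$. There is an almost surely finite random constant $C$ such that, for all $g_1,\dots,g_l$,
\[
\operatorname{dist}\bigl(\CD_{\{1,\dots,l\}}F,\ \operatorname{Im}\CD F\bigr)\le C\sum_{\{I_1,\dots,I_b\}}|\CD_{I_1}F|\cdots|\CD_{I_b}F|\;,
\]
where the sum runs over the partitions of $\{1,\dots,l\}$ into $b\ge2$ blocks.
\end{lemma}

\begin{proof}
Up to permutations of the coordinates of $F$, countably many events of the form
\[
\Omega'=\bigl\{\operatorname{rank}\CD F=j\;,\ |\det(\CD_{h_{c'}}F_c)_{c,c'\le j}|>\delta\bigr\}
\]
with deterministic $h_{c'}$ cover $\Omega$. (For $j=0$ the second condition is void.) Fix one of them. Call $\Phi\in\mathbf D^\infty$ \emph{subordinate} if $\CD\Phi$ lies in the span of $\CD F_1,\dots,\CD F_j$ almost surely on $\Omega'$. We can then write
\begin{equation}\label{e:subord}
\CD\Phi=\sum_{c\le j}\partial_c\Phi\;\CD F_c\qquad\text{on }\Omega'\;.
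\end{equation}
By Cramer's rule, with a smooth cut-off on the determinant, the coefficients $\partial_c\Phi$ can be taken in $\mathbf D^\infty$.

The operator $\CD$ is local: if $X=0$ almost surely on a measurable set, then so is $\CD X$ \cite[Prop.~1.3.16]{Nua}. We may thus differentiate \eqref{e:subord} on $\Omega'$. Since second derivatives are symmetric, so is the tensor $\sum_c\CD(\partial_c\Phi)\otimes\CD F_c$. As the $\CD F_c$ are linearly independent, each $\CD(\partial_c\Phi)$ lies in their span. Hence $\partial_c\Phi$ is again subordinate.

Write $F=(F',F'')$ with $F'=(F_1,\dots,F_j)$. The components of $F''$ are subordinate, so repeated differentiation of \eqref{e:subord} gives Fa\`a di Bruno's formula on $\Omega'$:
\[
\CD_{\{1,\dots,l\}}F''=\sum_{\{I_1,\dots,I_b\},\ b\ge1}\partial^bF''\bigl(\CD_{I_1}F',\dots,\CD_{I_b}F'\bigr)\;.
\]
The range of $\CD F$ is the graph of the linear map $\partial F''$. The claim follows by separating the term with $b=1$.
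\end{proof}

\subsection{Derivatives at small scales}

Fix indices $i_1,\dots,i_l\in\{1,\dots,n\}$ and bounded measurable functions $\gamma_1,\dots,\gamma_l$ supported in $Q_1=[0,1]\times[-1,1]$. For a non-empty $I\subset\{1,\dots,l\}$, let $\mathfrak T(I)$ be the set of rooted trees with vertex set $I$. If $\ft$ has root $\alpha$, to which the subtrees $\ft_1,\dots,\ft_b$ are attached (possibly $b=0$), set recursively
\[
\Upsilon_\ft=D^bG_{i_\alpha}(\Upsilon_{\ft_1},\dots,\Upsilon_{\ft_b})\;,\qquad\sigma_\ft=\gamma_\alpha\prod_{c\le b}(\bar P\star\sigma_{\ft_c})\;,\qquad c_\ft=\int\sigma_\ft\;.
\]
Here $\bar P$ is the heat kernel on $\R$, extended by zero to negative times, and $\star$ is space-time convolution. By multilinearity, $E(z)$ is the span of the vectors $\Upsilon_\ft(z)$ over all $l$, all indices and all trees.

Fix $x\in S^1$ and a deterministic $u_0$. For small $r$, let $t=T-r$ and
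\[
\gamma_\alpha^r(s,y)=\gamma_\alpha\Bigl(\frac{s-t}{r^2},\frac{y-x}{r}\Bigr)\;,\qquad g_\alpha=\gamma_\alpha^r\,\e_{i_\alpha}\;.
\]
These directions are supported in the cell $Q=[t,t+r^2]\times[x-r,x+r]$. Set $w_I=\CD_Iu$ and $\varrho_r=rP_r(0)\asymp r^{1/2}$.

\begin{lemma}\label{lem:trees}
As $r\to0$, one has in probability
\[
\frac{w_I(T,y)}{r^{2|I|}\varrho_r}\to\one_{y=x}\sum_{\ft\in\mathfrak T(I)}c_\ft\,\Upsilon_\ft(u(T,x))\qquad\text{for each }y\in S^1\;.
\]
\end{lemma}

\begin{proof}
The process $w_I$ vanishes before time $t$. Differentiating the mild equation gives
\begin{equation}\label{e:wI}
w_I=S_I+K\bigl(\CD_IH(u)\bigr)+\sum_iK_i\bigl(\CD_IG_i(u)\bigr)\;,\qquad S_I=\sum_{\alpha\in I}K\bigl(\gamma_\alpha^r\,\CD_{I\setminus\{\alpha\}}G_{i_\alpha}(u)\bigr)\;,
\end{equation}
where $\CD_I\Phi(u)=\sum D^b\Phi(u)(w_{I_1},\dots,w_{I_b})$, the sum being over partitions of $I$.

For $s\in[t,T]$, let $\varrho(s,y)=rP_{s-t+r^2}(y-x)$. Then $\varrho\lesssim1$ everywhere and $\varrho\gtrsim1$ on $Q$. By the semigroup property, $K\one_Q\lesssim r^2\varrho$. If $X$ vanishes before time $t$ and $|X|_p\le\varrho$ pointwise, then \eqref{e:heat} and \eqref{e:BDG} give
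\[
|K_iX(s,y)|_p^2\lesssim r^2P_{(s-t+r^2)/2}(y-x)\int_t^s\frac{ds'}{\sqrt{(s-s')(s'-t+r^2)}}\lesssim(s-t+r^2)^{1/2}\varrho(s,y)^2\;,
\]
and also $|KX(s,y)|_p\le(s-t)\varrho(s,y)$. We deduce by induction on $|I|$ that, for small $r$,
\begin{equation}\label{e:wbound}
w_I=O(r^{2|I|}\varrho)\;,\qquad w_I-S_I=O\bigl((s-t+r^2)^{1/4}r^{2|I|}\varrho\bigr)\;.
\end{equation}
Indeed, the induction hypothesis gives $S_I=O(r^{2|I|}\varrho)$. It gives the same bound for the terms of $\CD_IH(u)$ and $\CD_IG_i(u)$ with at least two blocks. The terms with one block are linear in $w_I$. They can be absorbed, because $s-t+r^2\le2r$ and because $\sup|w_I|_p/\varrho$ is finite for fixed $r$.

Let $Z=u(T,x)$. On $Q$ we have $u=Z+O(r^{1/4})$ by \eqref{e:ureg}, and $w_I=S_I+O(r^{2|I|+1/2})$ by \eqref{e:wbound}. After rescaling $Q$ to $Q_1$, the operator $r^{-2}K$ becomes convolution with $\bar P$, up to an error that vanishes as $r\to0$. A second induction on $|I|$ therefore shows that
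\begin{gather*}
r^{2-2|I|}\sum_{\alpha\in I}\gamma^r_\alpha\,\CD_{I\setminus\{\alpha\}}G_{i_\alpha}(u)\to\sum_{\ft\in\mathfrak T(I)}\Upsilon_\ft(Z)\,\sigma_\ft\;,\\
r^{-2|I|}w_I\to\sum_{\ft\in\mathfrak T(I)}\Upsilon_\ft(Z)\,\bar P\star\sigma_\ft\;,
\end{gather*}
in every $L^p(\Omega)$ and uniformly on $Q_1$, the left hand sides being evaluated at $(t+r^2s,x+ry)$. Here we used that a tree on $I$ is the same thing as a root $\alpha$, a partition of $I\setminus\{\alpha\}$, and a tree on each block.

Finally, $P_{T-s}(x-y)/P_r(0)\to1$ uniformly for $(s,y)\in Q$, and the rescaling has Jacobian $r^3$. This gives the stated limit for $S_I(T,x)$. By \eqref{e:wbound}, $w_I(T,x)$ has the same limit. For $y\ne x$, it suffices to note that $\varrho(T,y)/\varrho_r\to0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{theo:sharp}]
Let $F=(u(T,x_1),\dots,u(T,x_k))$, and let $\iota_j\colon\R^m\to(\R^m)^k$ be the inclusion of the $j$th factor. Apply Lemma~\ref{lem:trees} with $x=x_j$, and divide the inequality of Lemma~\ref{lem:rank} by $r^{2l}\varrho_r$. Each product on its right hand side contains at least two factors of order $\varrho_r$, so this side tends to zero in probability. Hence, almost surely,
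\begin{equation}\label{e:inrange}
\sum_{\ft\in\mathfrak T(\{1,\dots,l\})}c_\ft\,\iota_j\Upsilon_\ft(u(T,x_j))\in\operatorname{Im}\CD F\;.
\end{equation}

It remains to separate the trees. We have $c_\ft=\int_{Q_1^l}k_\ft\prod_\alpha\gamma_\alpha(\zeta_\alpha)\,d\zeta$, where
\[
k_\ft(\zeta_1,\dots,\zeta_l)=\prod_{\alpha\ne\text{root}}\bar P(\zeta_{\alpha'}-\zeta_\alpha)
\]
and $\alpha'$ denotes the parent of $\alpha$. We claim that the integrable functions $k_\ft$ are linearly independent. Given a tree $\ft_0$, fix distinct times such that each parent in $\ft_0$ comes later than its children. At these times, each $k_\ft$ is either zero or a positive multiple of the exponential of a quadratic form in the space variables, and $k_{\ft_0}$ is not zero. The quadratic form determines the edges of $\ft$, and the root is the latest vertex. Exponentials of distinct quadratic forms are linearly independent on any open set, and the $k_\ft$ are continuous where the times are distinct. So $k_{\ft_0}$ cannot occur in a linear relation, which proves the claim.

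It follows that, for finitely many choices of $(\gamma_1,\dots,\gamma_l)$, the vectors $(c_\ft)_\ft$ span all of $\R^{\mathfrak T(\{1,\dots,l\})}$. By \eqref{e:inrange}, each $\iota_j\Upsilon_\ft(u(T,x_j))$ belongs to $\operatorname{Im}\CD F$ almost surely. There are countably many trees and indices, so almost surely
\[
E(u(T,x_1))\times\dots\times E(u(T,x_k))\subset\operatorname{Im}\CD F\;.
\]
In particular, $\CD F$ is onto on the event $\{F\in U^k\}$. By the criterion of Bouleau and Hirsch \cite{BH}, the image under $F$ of the restriction of $\P$ to $\{\CD F\text{ is onto}\}$ is absolutely continuous. This proves the first statement.

Now let the $G_i$ be analytic and $H=0$. For every $z$, the Taylor series of $G_i$ at $z$ maps $E(z)$ into itself. By analytic continuation, $G_i(z+E(z))\subset E(z)$. If no proper affine subspace is tangent to all the $G_i$, then $U=\R^m$ and the first statement applies. Conversely, suppose that $G_i(z+E)\subset E$ for all $i$, for some $z$ and some proper subspace $E$. Picard iteration shows that the solution started from $u_0\equiv z$ takes values in $z+E$, so that $u(T,x)$ has no density.
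\end{proof}

\begin{thebibliography}{BGHZ22}\small
\bibitem[AS05]{AS} A.~Agrachev and A.~Sarychev. Navier--Stokes equations: controllability by means of low modes forcing. \emph{J. Math. Fluid Mech.} 7 (2005).
\bibitem[BGHZ22]{BGHZ} Y.~Bruned, F.~Gabriel, M.~Hairer and L.~Zambotti. Geometric stochastic heat equations. \emph{J. Amer. Math. Soc.} 35 (2022).
\bibitem[BH91]{BH} N.~Bouleau and F.~Hirsch. \emph{Dirichlet Forms and Analysis on Wiener Space}. De Gruyter, 1991.
\bibitem[BM07]{BM} Y.~Bakhtin and J.~Mattingly. Malliavin calculus for infinite-dimensional systems with additive noise. \emph{J. Funct. Anal.} 249 (2007).
\bibitem[BP98]{BP} V.~Bally and \'E.~Pardoux. Malliavin calculus for white noise driven parabolic SPDEs. \emph{Potential Anal.} 9 (1998).
\bibitem[BT05]{BT} F.~Baudoin and J.~Teichmann. Hypoellipticity in infinite dimensions and an application in interest rate theory. \emph{Ann. Appl. Probab.} 15 (2005).
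\bibitem[CHN21]{CHN} L.~Chen, Y.~Hu and D.~Nualart. Regularity and strict positivity of densities for the nonlinear stochastic heat equation. \emph{Mem. Amer. Math. Soc.} 273 (2021).
\bibitem[DKN09]{DKN} R.~Dalang, D.~Khoshnevisan and E.~Nualart. Hitting probabilities for systems of non-linear stochastic heat equations with multiplicative noise. \emph{Probab. Theory Related Fields} 144 (2009).
\bibitem[DPZ96]{DPZ} G.~Da Prato and J.~Zabczyk. \emph{Ergodicity for Infinite Dimensional Systems}. Cambridge University Press, 1996.
\bibitem[EH01]{EH} J.-P.~Eckmann and M.~Hairer. Uniqueness of the invariant measure for a stochastic PDE driven by degenerate noise. \emph{Comm. Math. Phys.} 219 (2001).
\bibitem[EL94]{EL} K.~D.~Elworthy and X.-M.~Li. Formulae for the derivatives of heat semigroups. \emph{J. Funct. Anal.} 125 (1994).
\bibitem[GH19]{GH} A.~Gerasimovi\v{c}s and M.~Hairer. H\"ormander's theorem for semilinear SPDEs. \emph{Electron. J. Probab.} 24 (2019).
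\bibitem[HM11]{HM11} M.~Hairer and J.~Mattingly. A theory of hypoellipticity and unique ergodicity for semilinear stochastic PDEs. \emph{Electron. J. Probab.} 16 (2011).
\bibitem[HM18]{HM18} M.~Hairer and J.~Mattingly. The strong Feller property for singular stochastic PDEs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018).
\bibitem[H\"or67]{Hor} L.~H\"ormander. Hypoelliptic second order differential equations. \emph{Acta Math.} 119 (1967).
\bibitem[HP15]{HP} M.~Hairer and \'E.~Pardoux. A Wong--Zakai theorem for stochastic PDEs. \emph{J. Math. Soc. Japan} 67 (2015).
\bibitem[HS22]{HS} M.~Hairer and P.~Sch\"onbauer. The support of singular stochastic partial differential equations. \emph{Forum Math. Pi} 10 (2022).
\bibitem[KS15]{KS} A.~Kulik and M.~Scheutzow. A coupling approach to Doob's theorem. \emph{Rend. Lincei Mat. Appl.} 26 (2015).
\bibitem[LR95]{LR} G.~Lebeau and L.~Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations} 20 (1995).
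\bibitem[MN08]{MN} C.~Mueller and D.~Nualart. Regularity of the density for the stochastic heat equation. \emph{Electron. J. Probab.} 13 (2008).
\bibitem[Nua06]{Nua} D.~Nualart. \emph{The Malliavin Calculus and Related Topics}. Second edition, Springer, 2006.
\bibitem[Oco88]{Oco} D.~Ocone. Stochastic calculus of variations for stochastic partial differential equations. \emph{J. Funct. Anal.} 79 (1988).
\bibitem[PZ93]{PZh} \'E.~Pardoux and T.~Zhang. Absolute continuity of the law of the solution of a parabolic SPDE. \emph{J. Funct. Anal.} 112 (1993).
\bibitem[PZ95]{PZa} S.~Peszat and J.~Zabczyk. Strong Feller property and irreducibility for diffusions on Hilbert spaces. \emph{Ann. Probab.} 23 (1995).
\bibitem[SV72]{SV} D.~Stroock and S.~R.~S.~Varadhan. On the support of diffusion processes with applications to the strong maximum principle. \emph{Proc. Sixth Berkeley Symp.}, Vol.~III (1972).
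\bibitem[Wal86]{Wal} J.~Walsh. An introduction to stochastic partial differential equations. \emph{Lecture Notes in Math.} 1180, Springer, 1986.
\end{thebibliography}

\end{document}
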